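\documentclass[a4paper,12pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\title{Approximate edge-decomposition of graphs into trees almost as large as the minimum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Bar\'at and Gerbner conjectured that $t$ edge-disjoint spanning trees force a graph of size divisible by $t$ to decompose into copies of any tree with $t$ edges. We prove an asymptotic form of this conjecture for all trees of maximum degree $o(t/\log t)$. Only the minimum degree of the host graph matters, and the trees may differ from one another. If $G$ is any graph of minimum degree $d$, then every family of trees with at most $(1-\eps)d$ edges each, maximum degree at most $c_\eps d/\log d$, and total size at most $(1-\eps)|E(G)|$ packs into $G$. The bound on the size of the trees is asymptotically best possible. We also prove that, for large $t$, minimum degree $1.6t$ forces an exact fractional decomposition into any tree with $t$ edges. In particular the Graham--H\"aggkvist conjecture for $2t$-regular graphs holds fractionally for large $t$.
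\end{abstract}

MSC: 05C70, 05C05, 05D40

\section{Introduction}

Graphs are finite and simple, trees have at least one edge, and logarithms are natural. The trees $T_1,\dots,T_k$ {\it pack} into $G$ if $G$ contains pairwise edge-disjoint copies of them. A packing of copies of $T$ that uses every edge of $G$ is a {\it $T$-decomposition}.

Bar\'at and Thomassen \cite{bt} conjectured that for each tree $T$ some edge-connectivity $k_T$ forces a $T$-decomposition, provided that $|E(T)|$ divides $|E(G)|$. Bar\'at and Gerbner \cite{bg} settled the first case in which $T$ is neither a path nor a star. They also proposed a precise quantitative form.

\begin{conj}\label{spt}
If $T$ is a tree with $t$ edges, then every graph of size divisible by $t$ with $t$ edge-disjoint spanning trees has a $T$-decomposition.
\end{conj}

The existence of $k_T$ was established by Bensmail, Harutyunyan, Le, Merker and Thomass\'e \cite{bhlmt}, building on work of Merker \cite{merker}. Hasanvand \cite{has} showed that edge-connectivity $O(t)$ is enough if the minimum degree is exponentially large in $t$, or if the girth exceeds the diameter of $T$. The purpose of these extra assumptions is to keep the vertices of each copy of $T$ distinct.

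When the degrees are linear in $t$, this is a serious difficulty even for regular graphs. It is at the centre of an older conjecture of Graham and H\"aggkvist, see \cite{hagg}.

\begin{conj}\label{gh}
If $T$ is a tree with $t$ edges, then every $2t$-regular graph has a $T$-decomposition.
\end{conj}

Both conjectures contain Ringel's conjecture on $K_{2t+1}$, proved for large $t$ by Montgomery, Pokrovskiy and Sudakov \cite{mps} and by Keevash and Staden \cite{ks}. Approximate decompositions into large trees are known in complete, dense or random hosts. B\"ottcher, Hladk\'y, Piguet and Taraz \cite{bhpt} found them in $K_n$ for trees of bounded degree, and Allen, B\"ottcher, Hladk\'y and Piguet \cite{abhp} allowed degrees $o(n/\log n)$. Ferber and Samotij \cite{fs} treated $G(n,p)$, with degrees up to $cnp/\log n$ for almost spanning trees. Condon, Kim, K\"uhn and Osthus \cite{ckko} treated regular hosts of degree at least $(1/2+o(1))n$ and trees of bounded degree. For arbitrary $d$-regular hosts, Montgomery, M\"uyesser, Pokrovskiy and Sudakov \cite{mmps} obtained approximate decompositions into paths of length about $d$.

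In Section~\ref{main} we show that the minimum degree alone is sufficient. The host may have any order, and its degrees may be arbitrarily uneven.

\medskip

\noindent{\bf Theorem} {\it
Let $0<\eps<1$, and let $G$ be a graph of minimum degree at least $d\ge2$. Let $T_1,\dots,T_k$ be trees, each with at most $(1-\eps)d$ edges and maximum degree at most $\Delta$. If
\[
\sum_{i=1}^k|E(T_i)|\le\left(1-12000\sqrt{\frac{\Delta\log d}{\eps^3d}}\right)|E(G)|,
\]
then $T_1,\dots,T_k$ pack into $G$.}

\medskip

The graph $K_{d+1}$ shows that the trees cannot have more than $d$ edges. The full statement, Theorem~\ref{fo}, admits larger trees when $G$ has small codegrees. Applying the theorem with $d=\lceil(1+\eps)t\rceil$ and with $\eps/2$ in place of $\eps$, we obtain asymptotic forms of both conjectures.

\begin{cor}\label{cor}
For every $\eps\in(0,1)$ there is a $c>0$ with the following property. Let $T$ be a tree with $t\ge2$ edges and maximum degree at most $ct/\log t$. If $G$ has minimum degree at least $(1+\eps)t$, then edge-disjoint copies of $T$ cover all but at most $\eps|E(G)|$ edges of $G$. In particular this holds if $G$ has $(1+\eps)t$ edge-disjoint spanning trees, and if $G$ is $2t$-regular.
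\end{cor}

Our second result has no error term and no restriction on the tree. A {\it fractional $T$-decomposition} assigns non-negative weights to the copies of $T$ in $G$ so that the copies through any edge have total weight $1$.

\begin{theorem}\label{frac}
Let $t$ be sufficiently large, and let $T$ be any tree with $t$ edges. Every graph of minimum degree at least $1.6t$ has a fractional $T$-decomposition.
\end{theorem}

We do not obtain exact integral decompositions, so neither conjecture is settled here.

The proof of the main theorem has three parts.

\noindent 1. We define a random greedy embedding of a tree. Apart from exceptional outcomes, its law does not depend on the edge of the tree at which it starts. Therefore every edge of the tree, however far from the start, is spread evenly over the host.\\
2. We show that exceptional outcomes are rare if the host has suitably bounded codegrees. Here the tree may be much larger than the degrees of the host.\\
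3. We remove random trees one after another. The remaining graph keeps the codegree property until almost all edges are gone.

The embedding uses thresholds and accumulated exposures. This device is modelled on the soft local times of Popov and Teixeira \cite{pt}, with one uniform threshold per vertex in place of a Poisson process. The idea of looking for invariance under a change of root comes from the recent proof of the Erd\H os--S\'os conjecture by random vertex orderings, see the accounts in \cite{rs,wood}.

We use Chernoff's bounds in the following form, for $0<\eta\le1$. Let $X$ be a sum of adapted random variables with values in $[0,b]$, whose conditional means are bounded by constants with sum at most $y$. Then $\Prob(X\ge(1+\eta)y)\le\exp(-\eta^2y/(3b))$. A binomial variable $X$ of mean $y$ satisfies $\Prob(X\le(1-\eta)y)\le\exp(-\eta^2y/2)$. A sum of $k$ adapted variables, each conditionally dominated by an exponential variable of mean $1$, exceeds $(1+\eta)k$ with probability at most $\exp(-\eta^2k/4)$. All three bounds come from estimates on $\Ex e^{\theta X}$. By Jensen's inequality they also hold for any conditional expectation of $X$.

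We also need Freedman's inequality \cite{freedman}.

\begin{theorem}\label{freed}
Let $M_0=0,M_1,\dots,M_j$ be a martingale whose differences are at most $b$ in absolute value, and whose conditional variances always sum to at most $V$. Then for $z>0$,
\[
\Prob(M_j\ge z)\le\exp\left(-\frac{z^2}{2V+2bz/3}\right).
\]
\end{theorem}

\section{Making the embedding independent of the root}\label{root}

We will split vertices of large degree, so we work with graphs whose vertices remember their origin. A {\it labelled graph} is a graph $H$ in which each vertex $v$ has a label $\bar v$, and the labels on each closed neighbourhood are distinct. Let $L(v)$ be the set of labels of the neighbours of $v$. An {\it embedding} of a tree $T$ is a homomorphism $\varphi:T\to H$ for which the labels $\bar\varphi(x)$ of the vertices $\varphi(x)$, $x\in V(T)$, are distinct. These labels are {\it used}, and all others are {\it unused}. An {\it arc} is an ordered pair of adjacent vertices.

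Let $T$ have $t$ edges. A {\it search order} of $T$ is an ordering $x_0,\dots,x_t$ of $V(T)$ in which each $x_i$ with $i\ge1$ has exactly one earlier neighbour, its {\it parent}. Any arc of $T$ can serve as $(x_0,x_1)$.

Given a search order and an arc $(v_0,v_1)$ of $H$, we define the {\it race} as follows. Put $\varphi(x_0)=v_0$ and $\varphi(x_1)=v_1$. Every other label $w$ receives an independent {\it threshold} $\xi_w$, uniform in $(0,1)$, and has {\it exposure} $0$. For $i=2,\dots,t$ we perform the following step.

\begin{quote}
{\it Step $i$.} Let $v$ be the image of the parent of $x_i$. If all labels in $L(v)$ are used, then the race ends without an outcome. Otherwise raise the exposures of all unused labels in $L(v)$ at unit speed, until one of them reaches its threshold. Let $\varphi(x_i)$ be the neighbour of $v$ with that label.
\end{quote}

Ties have probability zero. Exposures are never reset. All that the race reveals about an unused label is that its threshold exceeds its exposure. Hence we have the following property.

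\begin{quote}
$(*)$ Given the images and the durations of steps $2,\dots,i$, the thresholds of the unused labels are independent, and each is uniform between its current exposure and $1$.
\end{quote}

Whatever the search order, a vertex $x$ is the parent of exactly $\deg_T(x)-1$ of the vertices $x_2,\dots,x_t$. Accordingly, a {\it timed embedding} is a pair $\omega=(\varphi,g)$, where $\varphi$ is an embedding and $g$ is a family of positive reals $g_{x,j}$, for $x\in V(T)$ and $1\le j<\deg_T(x)$. The {\it outcome} of the race is the timed embedding in which $g_{x,j}$ is the duration of the $j$th step with parent $x$.

For a timed embedding put $\tau_x=\sum_jg_{x,j}$. For a label $w$ put
\[
a(w)=\sum\big\{\tau_x:\ w\in L(\varphi(x)),\ \text{and } w\ne\bar\varphi(y)\text{ for all } y\in N_T(x)\big\}.
\]
If $w$ is unused, then $a(w)$ is its final exposure. We call $\omega$ {\it light} if $a(w)<1$ for every label $w$, and $a(\bar\varphi(y))+\tau_x<1$ for every arc $(x,y)$ of $T$. Let $\nu_T$ be the measure on light timed embeddings that has density
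\[
\prod_{w\text{ unused}}\big(1-a(w)\big)
\]
with respect to counting measure in $\varphi$ and Lebesgue measure in $g$. These definitions do not refer to a search order.

\begin{lem}\label{inv}
Fix a search order and a starting arc $(v_0,v_1)$. Let $A$ be a measurable set of light timed embeddings with $\varphi(x_0)=v_0$ and $\varphi(x_1)=v_1$. Then the race has an outcome in $A$ with probability $\nu_T(A)$.
\end{lem}

\begin{proof}
Fix $\varphi$. Write $g_i$ for the coordinate of $g$ that belongs to step $i$, and $u_i$ for the image of the parent of $x_i$. The outcome is $(\varphi,g)$ if and only if
\begin{equation}\label{thr}
\xi_{\bar\varphi(x_i)}=\sum\big\{g_j:\ 2\le j\le i,\ \bar\varphi(x_i)\in L(u_j)\big\}\qquad(2\le i\le t),
\end{equation}
and $\xi_w>a(w)$ for every unused label $w$. The linear map from $(g_2,\dots,g_t)$ to the right-hand sides of (\ref{thr}) is triangular with unit diagonal, so it preserves Lebesgue measure.

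The only neighbour of $x_i$ in $T$ that precedes $x_i$ is its parent $x$. Hence the right-hand side of (\ref{thr}) is at most $a(\bar\varphi(x_i))+\tau_x$. For light $(\varphi,g)$ it therefore lies in $(0,1)$, where the threshold has density $1$. The conditions on the unused labels are independent of (\ref{thr}) and have probability $\prod(1-a(w))$.
\end{proof}

Let $\mu_T(\varphi)$ be the $\nu_T$-measure of the set of light timed embeddings with first coordinate $\varphi$. We regard $\mu_T$ as a measure on embeddings.

\begin{lem}\label{marg}
Let $(y,x)$ be an arc of $T$, and let $(u,v)$ be an arc of $H$.\\
(i) The value $\mu_T\{\varphi(y)=u,\ \varphi(x)=v\}$ is the probability that a race started with $y\mapsto u$, $x\mapsto v$ has a light outcome. In particular it is at most $1$.\\
(ii) If $z\in N_T(x)\setminus\{y\}$ and $u'\in N_H(v)\setminus\{u\}$, then
\[
\mu_T\{\varphi(y)=u,\ \varphi(x)=v,\ \varphi(z)=u'\}\le\frac1{\deg_H(v)-1}.
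\]
(iii) If the starting arc is uniformly random, then for every search order the law of the outcome, restricted to light timed embeddings, is $\nu_T/(2|E(H)|)$.
\end{lem}

\begin{proof}
Parts (i) and (iii) are immediate from Lemma~\ref{inv}. For (ii) take a search order beginning with $y,x,z$. All exposures are $0$ before step~2, so this step chooses a uniformly random vertex of $N_H(v)\setminus\{u\}$.
\end{proof}

Give each embedding $\varphi$ the weight $\mu_T(\varphi)/(2t)$, and let the {\it load} of an edge of $H$ be the total weight of the embeddings that use it. As $T$ has $2t$ arcs, each load is an average of the probabilities in Lemma~\ref{marg}(i). This already yields the fractional result.

\begin{proof}[Proof of Theorem~\ref{frac}]
First let $H$ be a graph of minimum degree $d\ge1.59t$, in which every vertex is its own label. Run a race from any arc. In step $i$ at least $d-i+1$ unused labels compete. By $(*)$ the duration of this step is conditionally dominated by an exponential variable of rate $d-i+1$. So the total duration is dominated by a sum of independent variables, with variance at most $t/(d-t)^2<3/t$ and mean at most
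\[
\log\frac d{d-t}\le\log\frac{1.59}{0.59}<0.992.
\]
By Chebyshev's inequality the total duration is below $1$ with probability at least $1-1/2000$ if $t$ is large. In that case the outcome is light, since for an arc $(x,y)$ of $T$ the term $\tau_x$ does not occur in $a(\bar\varphi(y))$. Thus all loads in $H$ lie between $1-1/2000$ and $1$.

Now suppose that $G$ has minimum degree at least $1.6t$ and no fractional $T$-decomposition. By Farkas' lemma there is a function $f:E(G)\to\mathbb R$ with positive total, whose sum on each copy of $T$ is at most $0$. Let $P$ be the sum of its positive values and $-Q$ the sum of its negative values, so $P>Q\ge0$.

Split each vertex $v$ into $\lceil\deg(v)/1000\rceil$ vertices of degree at most $1000$. By Vizing's theorem the resulting graph has a proper edge-colouring with $1001$ colours. In some colour, the edges with $f<0$ have $f$-sum at most $-Q/1001$. Deleting these edges from $G$ leaves a graph $H$ of minimum degree at least $1.59t$. Summing $f$ over the weighted embeddings into $H$, we get
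\[
0\ge\Big(1-\frac1{2000}\Big)P-\Big(1-\frac1{1001}\Big)Q>0,
\]
a contradiction.
\end{proof}

In the last proof we bounded each exposure by the total duration. This is of no use once most edges of the host have been removed, because the total duration is then far above $1$. However, a fixed label is then exposed in only a small proportion of the steps.

For a vertex $v$ and a label $w\ne\bar v$ let
\[
N(v,w)=\{u\in N(v):\ w\in L(u)\}.
\]
We call $v$ {\it $(D,\rho)$-good} if $\deg(v)\ge D$ and $|N(v,w)|\le\rho\deg(v)$ for all $w\ne\bar v$. Otherwise $v$ is {\it bad}. An embedding is {\it good} if all vertices in its image are good.

\begin{lem}\label{key}
Let $0<\eta\le1/25$, $d\ge2$, $\Delta\ge1$ and $D,\rho>0$ satisfy
\begin{equation}\label{num}
\eta^3D\min\{\rho,1/\Delta\}\ge400\log d.
\end{equation}
Let $H$ be a labelled graph of maximum degree at most $2d$, in which exactly $b$ edges have an end that is not $(D,\rho)$-good. Let $T$ be a tree with $t\le d^2$ edges and maximum degree at most $\Delta$, where $\rho t\le(1-15\eta)D$. Then
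\[
\tfrac12\,\mu_T\{\varphi\text{ is good}\}\ge(1-d^{-10})|E(H)|-tb.
\]
\end{lem}

\begin{proof}
We may assume that $H$ has an edge. Fix a search order and run the race from a uniformly random arc. Let $S_i=T[x_0,\dots,x_i]$, and let $\omega_i$ be the timed embedding of $S_i$ produced by the race, if it gets that far. Thus $\omega_i$ is the outcome of a race for $S_i$. We compute its values $\tau_x$ and $a(w)$ with respect to $S_i$. Call a timed embedding {\it safe} if

\smallskip
\noindent(S1) all vertices in its image are good,\\
(S2) $\tau_x\le\eta$ for every vertex $x$, and\\
(S3) $a(w)\le1-2\eta$ for every label $w$.
\smallskip

Conditions (S2) and (S3) imply lightness. By Lemma~\ref{marg}(iii) it suffices to show that $\omega_t$ exists and is safe with probability at least $1-d^{-10}-tb/|E(H)|$.

For a safe timed embedding and a set $Y\subseteq V(H)$ put
\[
M(Y)=\sum_{u\in Y,\ \bar u\text{ unused}}\frac1{1-a(\bar u)}.
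\]
We call it {\it balanced at $x$} if the vertex $v=\varphi(x)$ satisfies
\[
M(N(v))\ge(1-\eta)\deg(v)\quad\text{and}\quad M(N(v,w))\le(1+\eta)\rho\deg(v)\ \text{ for all }w\ne\bar v.
\]
The vertex $v$ depends on the history of the race. We remove this dependence by changing the root.

\begin{claim}\label{bal}
For each $i$ and each $x\in V(S_i)$, the probability that $\omega_i$ is safe but not balanced at $x$ is at most $2d^{-25}$.
\end{claim}

\begin{proof}
This event is a set of light timed embeddings of $S_i$, defined without reference to a search order. By Lemma~\ref{marg}(iii) we may compute its probability with a search order of $S_i$ that begins at $x$. Condition on the starting arc $(v,v')$, where we may assume that $v$ is good. Let $\mathcal F$ denote the whole history of this race, that is, its images and durations.

Fix $Y\subseteq N(v)$, and let $B$ count the vertices $u\in Y\setminus\{v'\}$ with $\xi_{\bar u}>1-\eta$. Their labels are distinct, so $B$ is binomial with mean $\eta|Y\setminus\{v'\}|$. If the outcome is safe, then the bound on (\ref{thr}) in the proof of Lemma~\ref{inv} shows that every label chosen by the race has threshold at most $1-\eta$. Together with $(*)$ this gives
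\[
\Ex(B\mid\mathcal F)=\eta M(Y)\quad\text{whenever the outcome is safe.}
\]
We apply Chernoff's bounds to $\Ex(B\mid\mathcal F)$. For $Y=N(v)$ we have $(1-\eta)\deg(v)\le(1-\eta/2)(\deg(v)-1)$. So the outcome is safe and violates the first balance condition with probability at most $\exp(-\eta^3D/16)\le d^{-25}$. For $Y=N(v,w)$ the mean of $B$ is at most $\eta\rho\deg(v)$, and the corresponding probability is at most $\exp(-\eta^3\rho D/3)\le d^{-100}$. At most $4d^2$ of the sets $N(v,w)$ are non-empty.
\end{proof}

\begin{claim}\label{step}
Condition on $\omega_{i-1}$, and suppose that it is safe and balanced at the parent $x$ of $x_i$. Let $v=\varphi(x)$. Then step $i$ can be performed, and its duration is dominated by an exponential variable of rate $(1-\eta)D$. Moreover, for each $w\ne\bar v$, we have $\varphi(x_i)\in N(v,w)$ with probability at most $(1+4\eta)\rho$.
\end{claim}

\begin{proof}
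Put $M=M(N(v))\ge(1-\eta)D$. As $M>0$, some neighbour of $v$ has an unused label. For each such neighbour $u$, the time needed to reach its threshold is uniform in $(0,r_u)$, where $r_u=1-a(\bar u)\ge2\eta$. These times are independent by $(*)$. So the duration exceeds $s$ with probability $\prod_u\max\{0,1-s/r_u\}\le e^{-sM}$. In the same way, $u$ is chosen with probability at most
\[
\int_0^\infty\frac1{r_u}\,e^{-s(M-1/r_u)}\,ds\le\frac{1/r_u}{M-1/(2\eta)}\le\frac{1/r_u}{(1-2\eta)\deg(v)}.
\]
The sum of these bounds over $N(v,w)$ is at most $(1+\eta)\rho/(1-2\eta)\le(1+4\eta)\rho$.
\end{proof}

We return to the lemma. Let $\sigma$ be the first $i\ge1$ such that $i=t$, or $\omega_i$ is not safe, or $\omega_i$ is not balanced at the parent of $x_{i+1}$. Then $\omega_\sigma$ exists, the event $i\le\sigma$ is determined before step $i$, and Claim~\ref{step} applies to all steps $i\le\sigma$. By Claim~\ref{bal}, the probability that $\sigma<t$ and $\omega_\sigma$ is safe is at most $2td^{-25}$. It remains to consider the three ways in which $\omega_\sigma$ can fail to be safe.

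\smallskip
{\it Condition (S2) fails.} Each $\tau_x$ is a sum of at most $\Delta$ durations, conditionally dominated by exponential variables of rate $D/2$. So $\Ex\exp(D\tau_x/4)\le2^\Delta$. Hence (S2) fails with probability at most $(t+1)2^\Delta e^{-\eta D/4}\le d^{-20}$.

\smallskip
{\it Condition (S2) holds and (S3) fails.} Fix a label $w$. Call $x_i$ {\it marked} if $2\le i\le\sigma$, $w\in L(\varphi(x_i))$, and $w$ is not the label of the image of the parent of $x_i$. By Claim~\ref{step}, each vertex is marked with conditional probability at most $(1+4\eta)\rho$. Only $x_0$, $x_1$ and the marked vertices contribute to $a(w)$. If no vertex is marked, then $a(w)\le2\eta$ by (S2).

Otherwise, condition on the history up to the first step $\kappa$ that marks a vertex. Let $W$ be the sum of $\deg_T(x_i)-1$ over the marked $x_i$ with $i>\kappa$. Its terms are at most $\Delta$, and their conditional means are bounded by constants with sum at most $(1+4\eta)\rho t\le(1-11\eta)D$. Hence
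\[
W\le K:=\lfloor(1-10\eta)D\rfloor
\]
except with probability $\exp(-\eta^2D/(6\Delta))\le d^{-50}$.

Consider the steps up to $\sigma$ whose parent is a marked vertex other than $x_\kappa$. There are at most $W$ of them, and before each step we know whether it is of this kind. By Claim~\ref{step}, except with probability $\exp(-\eta^2K/4)\le d^{-50}$, the first $K$ of them (or all of them, if there are fewer) have total duration at most
\[
\frac{(1+\eta)K}{(1-\eta)D}\le1-7\eta.
\]
If neither exception occurs and (S2) holds, then $a(w)\le3\eta+1-7\eta<1-2\eta$.

In any run of the race, at most $2dt$ labels $w$ have a marked vertex. Summing over $w$, we bound the probability of the present case by $2dt\cdot2d^{-50}\le d^{-20}$.

\smallskip
{\it Only condition (S1) fails.} Then for some $i$ the timed embedding $\omega_i$ is light, and it maps the edge between $x_i$ and its parent to an edge with a bad end. By Lemma~\ref{marg}(i) and (iii), applied to $S_i$, this has probability at most $b/|E(H)|$ for each $i$.

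\smallskip
The four probabilities sum to at most $d^{-10}+tb/|E(H)|$, as required.
\end{proof}

\section{Proof of the main theorem}\label{main}

The next lemma will control the degrees and codegrees while trees are being removed.

\begin{lem}\label{decay}
Let $0<\eta\le1$ and $m\ge2$. Let $q_0=1,q_1,\dots,q_j$ be reals with $1/2\le q_{i+1}/q_i\le1-1/m$. Let $y\ge Y_0\ge Y_1\ge\dots\ge Y_j\ge0$ be an adapted sequence. Suppose that each decrement $Y_i-Y_{i+1}$ is at most $b$ and has conditional mean at most $2Y_i/m$. Put $\theta=\exp(-\eta^2q_jy/(33b))$.\\
(i) If $Y_i/q_i$ is a supermartingale, then $\Prob(Y_j>(1+\eta)q_jy)\le\theta$.\\
(ii) If $Y_i/q_i$ is a martingale and $Y_0=y$, then $\Prob(Y_j<(1-\eta)q_jy)\le2\theta$.
\end{lem}

\begin{proof}
Stop the process $Y_i/q_i$ when it first exceeds $(1+\eta)y$. Let $M_i$, with $M_0=0$, be the martingale part of the stopped process. Its differences are at most $b/q_j$ in absolute value. Before stopping we have $Y_i\le2q_iy$, so the conditional variance of $M_{i+1}-M_i$ is at most
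\[
\frac{b\cdot2Y_i/m}{q_{i+1}^2}\le\frac{16by}{mq_i}.
\]
As $\sum_{i<j}1/q_i\le m/q_j$, these variances sum to at most $16by/q_j$. By Theorem~\ref{freed}, each of the events $M_j\ge\eta y$ and $M_j\le-\eta y$ has probability at most $\theta$. If the process is stopped by time $j$, then the first event occurs. This proves (i). In (ii), if the process is not stopped and $Y_j<(1-\eta)q_jy$, then the second event occurs.
\end{proof}

The theorem in the Introduction is the case $\lambda=d$ of the following.

\begin{theorem}\label{fo}
Let $0<\eps<1$, let $d\ge2$ be an integer, and let $1\le\lambda\le d$. Let $G$ be a graph of minimum degree at least $d$. If $\lambda<d$, then assume that any two vertices of $G$ have at most $\lambda$ common neighbours. Let $T_1,\dots,T_k$ be trees, each with at most $(1-\eps)d^2/\lambda$ edges and maximum degree at most $\Delta$. If
\[
\sum_{i=1}^k|E(T_i)|\le\left(1-12000\sqrt{\frac{\Delta\log d}{\eps^3\lambda}}\right)|E(G)|,
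\]
then $T_1,\dots,T_k$ pack into $G$.
\end{theorem}

\begin{proof}
Put $m=|E(G)|$ and $\eta=\eps/25$, and define $p>0$ by
\begin{equation}\label{pdef}
\eta^3p^2\lambda=1000\Delta\log d.
\end{equation}
The trees have at most $(1-3p)m$ edges in total, so we may assume that $p<1/3$. Then $d>10^6$ and $p\ge1/d$. Extend the list $T_1,\dots,T_k$ by infinitely many single edges. It suffices to pack an initial segment of this list that has at least $(1-3p)m$ edges, since such a segment contains $T_1,\dots,T_k$.

Split each vertex of $G$ into vertices of degree between $d$ and $2d$, and label each of them by the vertex it came from. We get a labelled graph $H_0$ with the same edges as $G$. An embedding of a tree into $H_0$ gives a copy of that tree in $G$. The labels of the vertices of $N(v,w)$ are distinct common neighbours of $\bar v$ and $w$ in $G$. So, whether or not $\lambda=d$, in $H_0$ we have
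\begin{equation}\label{init}
|N(v,w)|\le\frac\lambda d\deg_{H_0}(v).
\end{equation}

Let $p_j=(1-1/m)^j$, and let $J$ be the last index with $p_J\ge p$. Then $p_J\le2p$ and $J\le m\log d$. For $j\le J$ put
\[
D_j=(1-\eta)p_jd\qquad\text{and}\qquad\rho_j=(1+4\eta)p_j\lambda/d.
\]
By (\ref{pdef}) these values satisfy (\ref{num}). If a tree of the list has $t$ edges, then $t\le d^2$ and
\[
\rho_jt\le(1+4\eta)(1-25\eta)p_jd\le(1-15\eta)D_j.
\]
Thus Lemma~\ref{key} applies with $D_j$ and $\rho_j$ to every tree of the list and every subgraph of $H_0$.

\medskip
{\it The process.} We define random spanning subgraphs $H_0\supseteq H_1\supseteq\dots\supseteq H_J$. Given $H_j$, let $T$ be the first tree of the list that is not yet placed, and let $t=|E(T)|$. Compute $\mu_T$ in $H_j$. Give every $(D_j,\rho_j)$-good embedding $\varphi$ the weight $\mu_T(\varphi)/(2t)$, and give all other embeddings weight $0$. Let $\ell(e)$ be the resulting load of an edge $e$ of $H_j$. By Lemma~\ref{marg}(i) we have $\ell(e)\le1$. We now make at most one of the following moves.

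\smallskip
\noindent 1. For each embedding $\varphi$, with probability $1/m$ times its weight, {\it place} $T$ by $\varphi$ and remove the edges of this copy.\\
2. For each edge $e$, with probability $(1-\ell(e))/m$, {\it discard} $e$, that is, remove it without using it.
\smallskip

The total weight is $\sum_e\ell(e)/t$, so these probabilities sum to at most $|E(H_j)|/m\le1$. With the remaining probability we do nothing. The result is $H_{j+1}$. Whatever the history, every edge of $H_j$ is removed with probability exactly $1/m$. In particular,
\begin{equation}\label{left}
\Ex|E(H_J)|=p_Jm\le2pm.
\end{equation}
We must show that few edges are discarded. For this we prove that bad vertices are rare. Fix a vertex $v$ and an index $j\le J$.

\medskip
{\it Degrees.} The sequence $\deg_{H_i}(v)/p_i$ is a martingale, and a move lowers the degree by at most $\Delta$. By Lemma~\ref{decay}(ii),
\begin{equation}\label{deg}
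\deg_{H_j}(v)\ge(1-\eta)p_j\deg_{H_0}(v)\ge D_j
\end{equation}
except with probability $2\exp(-\eta^2pd/(33\Delta))\le d^{-20}$.

\medskip
{\it Codegrees.} Fix a label $w\ne\bar v$, and let $Y_i$ be the size of $N(v,w)$ in $H_i$. This is the number of paths $vuu'$ in $H_i$ such that $u'$ has label $w$. These paths are edge-disjoint. An embedding uses each of the labels $\bar v$ and $w$ at most once, so a move destroys at most $2\Delta$ of them. Each path is destroyed with probability at most $2/m$.

For a lower bound on this probability, we estimate the chance that both edges of a path $vuu'$ are removed by the same move. Then a tree is placed and $u$ is good. If the current tree has $t$ edges, then it has at most $2t\Delta$ directed paths with two edges. By Lemma~\ref{marg}(ii) the chance is at most
\[
\frac1m\cdot\frac1{2t}\cdot\frac{2t\Delta}{D_i-1}\le\frac{\gamma_i}m,\qquad\text{where}\quad\gamma_i=\frac{2\Delta}{p_id}\le\frac12.
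\]
So each path is destroyed with probability at least $(2-\gamma_i)/m$. Hence $Y_i/q_i$ is a supermartingale, where
\[
q_0=1\qquad\text{and}\qquad\frac{q_{i+1}}{q_i}=\Big(1-\frac1m\Big)^2+\frac{\gamma_i}m.
\]
These ratios lie between $1/2$ and $1-1/m$. Since $\sum_{i<j}1/p_i\le m/p$, we also have
\[
p_j^2\le q_j\le p_j^2\exp\Big(\sum_{i<j}\frac{2\gamma_i}m\Big)\le p_j^2\exp\Big(\frac{4\Delta}{pd}\Big)\le(1+\eta)p_j^2.
\]
In view of (\ref{init}), we may apply Lemma~\ref{decay}(i) with $y=\lambda\deg_{H_0}(v)/d\ge\lambda$. It gives
\begin{equation}\label{codeg}
Y_j\le(1+\eta)^2p_j^2\,\frac\lambda d\deg_{H_0}(v)
\end{equation}
except with probability $\exp(-\eta^2p^2\lambda/(66\Delta))\le d^{-20}$.

As $(1+\eta)^2/(1-\eta)\le1+4\eta$, inequalities (\ref{deg}) and (\ref{codeg}) imply $Y_j\le\rho_j\deg_{H_j}(v)$. At most $4d^2$ labels $w$ have $Y_0>0$. Therefore $v$ fails to be $(D_j,\rho_j)$-good in $H_j$ with probability at most $d^{-10}$.

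\medskip
{\it Discarded edges.} Let $b_j$ be the number of edges of $H_j$ with a bad end. We have just shown that
\[
\Ex b_j\le d^{-10}\sum_v\deg_{H_0}(v)=2md^{-10}.
\]
The loads in $H_j$ sum to $\frac12\mu_T\{\varphi\text{ is good}\}$. So Lemma~\ref{key} gives
\[
\sum_{e\in E(H_j)}(1-\ell(e))\le d^{-10}m+d^2b_j.
\]
Hence each round discards an edge with probability at most $3d^{-8}$. The expected number of discarded edges is at most $3d^{-8}J\le pm$.

Together with (\ref{left}), this shows that the expected number of edges outside the placed trees is at most $3pm$. So in some run of the process the placed trees have at least $(1-3p)m$ edges. They form an initial segment of the list, and the proof is complete.
\end{proof}

\section*{Discussion}

A disjoint union of copies of $K_{d+1}$ contains no tree with more than $d$ edges. So the minimum degree in Corollary~\ref{cor} is asymptotically optimal for every tree to which it applies. The bound $d^2/\lambda$ in Theorem~\ref{fo} is also natural. In a random graph of constant density it is asymptotic to the number of vertices, and the trees may be almost spanning.

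Some bound on $\Delta$ is necessary. Consider edge-disjoint stars with $\lceil2d/3\rceil$ edges in $K_{d+1}$. There are at most $3(d+1)/4$ of them, so at least a quarter of the vertices are not centres. The edges among these vertices, about $1/16$ of all edges, stay uncovered. We do not know whether $c_\eps d/\log d$ can be replaced by $c_\eps d$.

The constant $1.6$ in Theorem~\ref{frac} comes from the inequality $\log(d/(d-t))<1$, and the same proof works for any constant above $e/(e-1)$. It would be interesting to know whether minimum degree $t$ always forces a fractional decomposition.

For trees of bounded degree and fixed $\eps$, the uncovered proportion of edges in Corollary~\ref{cor} is $O(\sqrt{\log t/t})$. Our argument makes no use of connectivity, and without connectivity some edges may have to stay uncovered, because the components need not have sizes divisible by $t$. To reach an exact decomposition one has to use the spanning trees in Conjecture~\ref{spt} to absorb this sparse remainder. We have not been able to do so.

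\end{document}
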